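# RECURRENCE AND DOMINANT EDGE FOR WALKS WITH CONVEX EDGE REINFORCEMENT

Claude

*Autonomous unpublished manuscript*

We prove that an edge-reinforced random walk with a convex, unbounded, not reciprocally summable weight function is recurrent on every graph of bounded degree, provided untraversed edges have small enough weight. This extends the theorem of Sabot and Tarrès and of Angel, Crawford and Kozma from linear weights to all convex weights and to their perturbations.

Together with the attracting edge theorem, this gives a counterpart of Davis's dichotomy on arbitrary graphs of bounded degree. For regular superlinear weights such as $k\log k$, we also show that a single random edge receives a proportion of the steps tending to 1, although every edge is traversed infinitely often.

No exchangeability is used. The proof combines an approximate conservation law for effective conductances with a Peierls argument on the clusters of heavily traversed edges.

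**1. Introduction.** Let $\mathcal G$ be a connected graph, finite or infinite, with degrees at most $D$, where $D\ge2$. Fix a vertex $v_0$, and write $|x|$ and $|e|$ for the distance from $v_0$ to a vertex $x$ or an edge $e$. Let $W(k)>0$, $k\ge0$, be a *weight* function. The edge-reinforced random walk $(I_n)$ starts at $I_0=v_0$. If $X_n^e$ counts the traversals of $e$ up to time $n$, then on $\{I_n=x\}$,

$$P(I_{n+1}=y\mid\mathcal F_n)=\frac{W(X_n^{\{x,y\}})}{\sum_{z\sim x}W(X_n^{\{x,z\}})},\qquad y\sim x,$$

where $\mathcal F_n=\sigma(I_0,\dots,I_n)$. Put $W^*(k)=\sum_{j=1}^{k-1}1/W(j)$, and consider the condition

$$\sum_k\frac1{W(k)}<\infty. \tag{H0}$$

For nondecreasing weights on $\mathbb Z$, Davis [5] showed that the walk is eventually confined to one edge if (H0) holds, and is recurrent otherwise. The first half of this dichotomy holds on every graph of bounded degree, by work of Sellke [17], Limic [10], Limic and Tarrès [11], and Cotar and Thacker [4].

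The lack of a general version of the second half was pointed out in [11]. One has since been obtained for the linear weights $W(k)=W(0)+k$ of Coppersmith and Diaconis [3]. Sabot and Tarrès [15] and Angel, Crawford and Kozma [1] proved that this walk is recurrent on every graph of bounded degree when $W(0)$ is small. Smallness cannot be dropped, either on trees [13] or on $\mathbb Z^d$, $d\ge3$ [6].

Both recurrence proofs represent the walk as a mixture of Markov chains, a representation special to linear weights. Work outside that case has concentrated on the once-reinforced walk; see [2, 8, 9]. We know of no earlier recurrence theorem for nonlinear weights that holds on arbitrary graphs of bounded degree.

We assume that there are a convex increasing function $V$ on $[0,\infty)$, with $V(0)=0$ and $V(1)=1$, and constants $\alpha,\Gamma>0$ such that

$$\left|\log\frac{W(k)}{V(k)}\right|\le\Gamma k^{-\alpha},\qquad k\ge1. \tag{H1}$$

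Every eventually convex unbounded weight satisfies (H1) after multiplication by a constant, which does not affect the walk. To see this, interpolate linearly, replace an initial part by a tangent of positive slope, and add a constant. Examples are $k+\sqrt k$, $k\log(1+k)$ and $k\log\log(3+k)$. The first is not convex, but it satisfies (H1) with $V(k)=k$.

Our main result is the following.

THEOREM 1. *Assume that* (H1) *holds and* (H0) *fails. For every sufficiently large $R$, there is $w_0=w_0(D,\alpha,\Gamma,R)>0$ such that, if $W(0)\le w_0$, the following hold almost surely.*

(i) *Every edge of $\mathcal G$ is traversed infinitely often.*

(ii) *There is a random variable $Z$ with an exponential tail such that, for all $n$ and all $e$ with $X_n^e\ge1$,*
$$W^*(X_n^e)\le\max_{f\ni v_0}W^*(X_n^f)-R(|e|-Z).$$

(iii) *If $\mathcal G$ is infinite, then $\max_{k\le n}|I_k|/W^*(n)$ stays bounded away from $0$ and $\infty$ as $n\to\infty$.*

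Theorem 1 is proved in Section 2. Since $w_0$ does not depend on $V$, it applies to families such as $W(k)=W(0)+V(k)$. For $V(k)=k$, it gives a new proof of the recurrence theorem of [1, 15].

COROLLARY 2. *Assume* (H1) *and let $W(0)$ be small enough, in terms of $D,\alpha,\Gamma$. Almost surely, the walk has an attracting edge if* (H0) *holds, and traverses every edge infinitely often otherwise.*

PROOF. By [4], Theorem 1.1, (H0) implies that on a graph of bounded degree only one edge is traversed infinitely often, almost surely (finite graphs are treated in Section 2 there). The other case is Theorem 1. □

The next theorem, proved in Section 3, describes where the recurrent walk spends its time. It uses the regularity condition

$$\sup_{k\ge1}\frac{k\,|W(k+1)-W(k)|}{W(k)}<\infty. \tag{H2}$$

Under (H1), the limit $\sigma=\lim W(k)/k$ exists in $[1,\infty]$.

THEOREM 3. *Assume that* (H1) *and* (H2) *hold and* (H0) *fails. Suppose that $\mathcal G$ is finite, or that $W(0)$ is small enough.*

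(i) *If $\sigma<\infty$, then $(X_n^e/n)_e$ converges almost surely to a random probability measure which charges every edge and decays exponentially in $|e|$.*

(ii) *If $\sigma=\infty$, then almost surely there is an edge $e_*$ such that $X_n^{e_*}/n\to1$.*

Thus, for these weights, superlinear growth is the exact condition for attraction to an edge in the sense of frequency.

REMARK. Some growth of $W$ is necessary in Theorem 1, since the once-reinforced walk on a regular tree of degree at least 3 is transient however strong the reinforcement [7]. We do not decide whether sublinear powers could be allowed. Nor do we treat large $W(0)$ on $\mathbb Z^2$.

**2. Proof of Theorem 1.** In 2.1 we encode the randomness by independent variables on the edges. In 2.2 we prove the conservation law, and in 2.3 we reduce the theorem to Proposition 7, which is proved in 2.4. We use elementary facts on electrical networks from [12]. The letter $K$ denotes constants depending only on $D,\alpha,\Gamma$. We may take $\alpha\le1/3$.

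2.1. *Preliminary notation and intuition.* We run the walk in continuous time, in a variant of Rubin's construction [5, 15, 17]. Each edge $e$ at the current position is crossed at rate $W(X^e)$. Let $L_t(x)$ be the time spent at $x$. Only times preceded by finitely many jumps are considered, and $[U]_s^t$ means $U_t-U_s$.

An edge is *open* once it has been traversed. Define
$$c_t(e)=V(X_t^e),\qquad a(k)=\int_1^k\frac{du}{V(u)},\qquad A_t(e)=a(X_t^e)\quad(e\text{ open}).$$
We call $A_t(e)$ the *age* of $e$. The *height* $h_t(x)$ is the largest age of an open edge at $x$. By (H1), $|a(k)-W^*(k)|\le K$. Since $V(u)\ge u$ for $u\ge1$,

$$j/k\le e^{a(j)-a(k)},\qquad 1\le j\le k. \tag{1}$$

To construct the process, take independent standard exponential variables $\xi_e$ for the edges and unit Poisson processes $\Pi_{xy}$ for the oriented edges. The edge $e=\{x,y\}$ is first traversed when $L(x)+L(y)$ reaches $\xi_e/W(0)$. The number of its later traversals from $x$ to $y$ is $\Pi_{xy}(U_t)$, where
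$$U_t=\int_0^tW(X^e)\mathbb 1_{\{X^e\ge1\}}\,dL(x).$$

The variable $\zeta'=\sup_u|\Pi_{xy}(u)-u|/(1+\Pi_{xy}(u))^{2/3}$ has an exponential tail, by Bernstein's inequality for the arrival times. As $U\le(1+\zeta')X^e$, (H1) gives
$$\Big|U_t-\int_0^tc(e)\,dL(x)\Big|\le K\int_0^t(X^e)^{-\alpha}\,dU\le K(1+\zeta')(X_t^e)^{1-\alpha}.$$
Let $M_t^{xy}$ be the number of traversals from $x$ to $y$, minus $\int_0^tc(e)\,dL(x)$. We have shown that

$$|M_t^{xy}|\le\zeta_e\,c_t(e)^{1-\alpha}\qquad\text{for all }t, \tag{2}$$

where the pairs $(\xi_e,\zeta_e)$ are i.i.d., $\zeta_e\ge1$ has an exponential tail, and their law depends only on $\alpha,\Gamma$. Write $\zeta(S)$ for the maximum of $\zeta_e$ over the edges touching a vertex set $S$, and $\zeta(x)=\zeta(\{x\})$.

Here is the idea of the proof. When $W(0)$ is small, a typical vertex is much lower than the other end of its oldest edge. Following oldest edges therefore leads steeply uphill to $v_0$, unless a local maximum is met on the way. We must show that a local maximum of prominence $H$ requires a connected set carrying of order $H$ atypical variables. The bound has to be linear, because $\mathcal G$ may grow exponentially.

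The conservation law provides two tools for this. A vertex can gain prominence only while all its routes to the outside contain young edges. Moreover, as it rises it pulls these routes up, with a lag that only atypical variables can make large.

2.2. *Preliminary results.* Define $\nu(V(u))=1/V'(u)$ for $u\ge1$, using right derivatives, and $\nu=1$ on $(0,1)$. By convexity, $\nu$ is nonincreasing and at most 1. Let $\Theta(w)=\int_1^w\nu(r)\,dr/r$, so that $A_t(e)=\Theta(c_t(e))$.

For a finite set $S$ and $x\in S$, let $C_t$ be the effective conductance from $x$ to $S^c$ in the network $c_t$. The next lemma says that $\Theta(C)-2L(x)$ is nearly constant. It plays the part that Schur complements of the random Schrödinger operator [16] play for linear weights.

LEMMA 4. *If $s\le t$ and $C_s\ge1$, then*
$$\big|[\Theta(C)-2L(x)]_s^t\big|\le K\log(2|S|)+K\zeta(S)|S|^2C_s^{-\alpha/2}.$$

PROOF. Only the $m\le D|S|$ edges touching $S$ matter. Put $\mathcal E=\zeta(S)m^2C_s^{-\alpha/2}$. Let $p$ be the voltage equal to 1 at $x$, and to 0 outside $S$ and at unvisited vertices. For $e=\{v,w\}$, set
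$$\phi(v)=\frac{p(v)^2}{C},\qquad\psi(e)=\frac{(\nabla_ep)^2}{C},\qquad\chi(v,w)=\frac{2p(v)(p(v)-p(w))}{C}.$$
Then

$$\chi(v,w)=\psi(e)+\phi(v)-\phi(w),\qquad\sum_wc(\{v,w\})\chi(v,w)=2\cdot\mathbb 1_{\{v=x\}}. \tag{3}$$

No edge carries more than the total current, so $|\nabla_ep|\le C/(C\vee c(e))$. Hence $|\chi|,\psi\le2/(C\vee c(e))$, and $\phi\le1/C$.

When the count of an open edge $f$ goes from $k$ to $k+1$, interpolate continuously by $c(f)=V(u)$, $u\in[k,k+1]$. Let $\partial$ be the derivative in $\log c(f)$. Then

$$\partial\log C=c(f)\psi(f)\le\min\{c(f)/C,\ C/c(f)\}. \tag{4}$$

Also, $\partial p$ is the potential of a current of size at most $C\wedge c(f)$ sent between the ends of $f$, with $x$ and $S^c$ grounded. Therefore
$$|\partial p|\le\frac{C}{C\vee c(f)},\qquad|\nabla_e\partial p|\le\frac{C}{C\vee c(e)\vee c(f)}.$$
It follows that

$$|\partial\phi|\le\frac K{C\vee c(f)},\qquad|\partial\chi(v,w)|+|\partial\psi(e)|\le\frac K{C\vee c(e)\vee c(f)}. \tag{5}$$

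At a first traversal, of which there are at most $m$, we instead use the bounds on $\phi,\psi,\chi$ themselves.

Sum $\int_{(s,t]}\chi_-(v,w)\,dM^{vw}$ by parts. At any jump, (2) gives $|M^{vw}|\le2\zeta_e(1\vee c_-(e))^{1-\alpha}$. By (5), all the jumps of a given open edge $f$ contribute at most
$$K\zeta_e\int_1^\infty(C_s\vee c)^{-\alpha}\,\frac{dc}c\le K\zeta_eC_s^{-\alpha/2}.$$
Each boundary term and each first traversal contributes at most $K\zeta_eC_s^{-\alpha}$. Summing over $(v,w)$ and using (3), we find that $2[L(x)]_s^t$ is the sum of $\chi_-$ over the steps of the walk, up to $K\mathcal E$. The terms in $\phi$ telescope, with an error of at most $K\mathcal E$ by (5). With the same error, we may replace $\psi_-(f)$ by $\int_k^{k+1}\psi(f)\,du$ and discard first traversals.

Now $\psi(f)\,du=\nu(c(f))\,d\log C$, whereas $d\Theta(C)=\nu(C)\,d\log C$. A first traversal changes $\Theta(C)$ by at most $1/C_s$. It remains to bound
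$$\int|\nu(c(f))-\nu(C)|\,d\log C\le\int|d\nu(w)|\int\mathbb 1_{\{w\text{ lies between }c(f)\text{ and }C\}}\,d\log C,$$
where $f$ is the edge being raised. For fixed $w$, the range $w/m\le C\le wm$ contributes at most $2\log m$ to the inner integral. By (4), each edge contributes at most $1/m$ in each of the two remaining ranges. The total variation of $\nu$ is at most 1, and the lemma follows. □

Let $b_t(x,S)$ be the largest $b$ such that some open path from $x$ to $S^c$ has all its ages at least $b$. For a sufficiently large constant $K_0$, put
$$\delta(S)=K_0\log\big(2|S|\zeta(S)\big).$$

LEMMA 5. *Let $s\le t$, and in* (i) *and* (ii) *assume that $b_s(x,S)$ is defined.*

(i) $[b(x,S)-2L(x)]_s^t\le\delta(S)$.

(ii) *If $b_s(x,S)\ge\delta(S)$, then $[b(x,S)-2L(x)]_s^t\ge-\delta(S)$.*

(iii) *For a visited vertex $x\ne v_0$, we have $|h_t(x)-2L_t(x)|\le K_0\zeta(x)$. The same holds at $v_0$ if $L(v_0)$ is counted from the first jump.*

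(iv) *If $e=\{x,y\}$ is open at time $s$, then $|[A(e)-L(x)-L(y)]_s^t|\le K_0\zeta_e$. The bound $\delta(S)$ also holds if $e\subset S$ and $A_s(e)\ge\delta(S)$.*

PROOF. Comparison with a path and with a cutset gives $|\Theta(C)-b|\le\log(D|S|)$. Let
$$\beta=\tfrac2\alpha\log(\zeta(S)|S|^2)+\log(D|S|).$$
For large $K_0$ we have $\beta+1\le\delta(S)/2$, and Lemma 4 gives $|[b-2L(x)]_s^t|\le\delta(S)/2$ whenever $b_s\ge\beta$. This proves (ii). The process $b$ is nonnegative and has jumps of at most 1, so $b-2L(x)$ increases by at most $\beta+1$ until $b$ first reaches $\beta$. This proves (i).

For (iii), apply Lemma 4 to $S=\{x\}$ from the first traversal of an edge at $x$.

For (iv), write $d(L(x)+L(y))=(dX^e-dM^{xy}-dM^{yx})/c_-(e)$. Summation by parts and (2) bound the quantity in (iv) by $K\zeta_ec_s(e)^{-\alpha}\le K\zeta_ee^{-\alpha A_s(e)}$. □

2.3. *Ponds and reduction to Proposition 7.* Call a vertex $x$ *good* if $\xi_e\ge\xi_0$ for all $e\ni x$, and $\zeta(v)\le\zeta_0$ for $v=x$ and all $v\sim x$. Otherwise $x$ is *bad*. Set $\omega(x)=0$ for good $x$, and $\omega(x)=M+\eta\zeta(x)$ for bad $x$.

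An *animal* is a finite nonempty connected set of vertices of $\mathcal G$. Its *value* is
$$\operatorname{val}(\mathcal A)=\sum_{x\in\mathcal A}(\omega(x)-1).$$
Let $F(S)$ be the largest value of an animal contained in $S$. This does not depend on time.

The constants are chosen in the following order.

1. Put $K_1=16+5\log(2D)$. Take $M$ so large that $\log(2D)+K_1+\log u\le u/4$ for all $u\ge M-1$.
2. Put $\lambda=2\log(4eD)$. Take $\eta>0$ small, then $\xi_0$ small and $\zeta_0$ large, so that $\mathbb E\exp(D^4\lambda\omega(x))\le2$ for all $x$.
3. Take $\kappa$ large, and then $\varepsilon\le1/(1000\kappa)$ small, as required below.
4. Take $w_0$ such that $2\xi_0/w_0-4K_0\zeta_0\ge1/\varepsilon$.

The vertices can be split into $D^4$ classes, within each of which the variables $\omega(x)$ are independent. At most $(eD)^n$ animals of size $n$ contain $v_0$. By Hölder's inequality,

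$$Z_0:=\sup_{\mathcal A\ni v_0}\big(\operatorname{val}(\mathcal A)+|\mathcal A|/2\big)\quad\text{satisfies}\quad\mathbb Ee^{\lambda Z_0}\le\sum_{n\ge1}(2eDe^{-\lambda/2})^n=1. \tag{6}$$

Fix a time. Order the open edges by age; in case of a tie, the edge opened first counts as older. Starting from the visited vertices as singletons, insert the edges from oldest to youngest, skipping those that would close a cycle. The vertex sets of the components that appear are the *clusters*, and the inserted edges are the *tree edges*. Every cluster with more than one vertex is the union of two *children* joined by a tree edge.

Borrowing terms from invasion percolation, we call a cluster $B$ not containing $v_0$ a *pond*, and its oldest open boundary edge its *outlet*. Its *level* $\ell(B)$ is the age of the outlet, and its *depth* is
$$d(B)=\max_{x\in B}h(x)-\ell(B).$$
The tree edges in $B$ have ages at least $\ell(B)$, and depth increases with inclusion. A pond is *smooth* if it consists of one good vertex, and *rough* otherwise.

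If a smooth pond $\{x\}$ has outlet $\{x,y\}$ with $y\ne v_0$, then Lemma 5(iii) and (iv), the latter applied from the opening time, give

$$h(y)\ge h(x)+2\xi_0/W(0)-4K_0\zeta_0\ge h(x)+1/\varepsilon. \tag{7}$$

In particular, a highest vertex of a pond with at least two vertices is bad. So, with $K_2=\zeta_0+1/\eta$,

$$F(B)\ge M-1\ge4\quad\text{and}\quad\zeta(B)\le K_2F(B)\qquad\text{for rough }B. \tag{8}$$

A *chain* is a sequence of disjoint ponds $B_1,\dots,B_k$ such that the outlet of $B_i$ leads into $B_{i+1}$ for $i<k$. Levels are nondecreasing along a chain. The chain is *inside* a pond $B$ if its ponds and its last outlet lie in $B$.

LEMMA 6. (i) *Let $T$ meet a cluster $B$, with $v_0\notin B\setminus T$, and let $x\in B\setminus T$. Start at $x$ and follow the outlets of the maximal clusters disjoint from $T$. This gives a chain of subsets of $B$ whose last outlet leads into $T\cap B$. We call it the chain from $x$ to $T$.*

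(ii) *The number $N$ of smooth ponds in a chain satisfies*

$$N\le1+\varepsilon\Big(\ell(B_k)-\ell(B_1)+\sum_{i\ge2}d(B_i)\Big). \tag{9}$$

*For a chain inside a pond $B$, we have $N\le\varepsilon\big(d(B)+\sum_id(B_i)\big)$.*

PROOF. The outlet of a maximal cluster disjoint from $T$ leads into its sibling, which meets $T$ and is a proper subset of $B$. Thus (i) follows by induction.

If the outlet of $B_i$ ends at $y_i\ne v_0$, then (7) gives $h(y_i)\ge\ell(B_i)+\varepsilon^{-1}\mathbb 1_{\{B_i\text{ smooth}\}}$. Also $\ell(B_{i+1})\ge h(y_i)-d(B_{i+1})$. Summing gives (9). Inside $B$, we can include $i=k$ and use $h(y_k)-\ell(B_1)\le d(B)$. □

Call a pond *tame* if it is smooth or if $d(B)\le10\kappa F(B)$.

PROPOSITION 7. *At every time, every pond is tame.*

For rough $B$, put $g(B)=F(B)-3\varepsilon d(B)$. If $B$ is tame, then $\varepsilon d(B)\le F(B)/100$, so $g(B)\ge F(B)/2$. We write $\sum'$ for a sum over the rough ponds of a chain.

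LEMMA 8. *Let $B$ be a pond whose proper subponds are tame.*

(i) *An animal meeting $B$ can be enlarged within $B$ to contain any given $x\in B$, at a loss of value of at most $\varepsilon d(B)$.*

(ii) *The union of a chain inside $B$ contains an animal of value at least $\sum'g(B_i)-\varepsilon d(B)$, passing through any given vertex of $B_1$ and through the inner end of the last outlet.*

(iii) *For disjoint animals $\mathcal A_1,\dots,\mathcal A_k\subset B$, we have $F(B)\ge\sum_j\operatorname{val}(\mathcal A_j)-2(k-1)\varepsilon d(B)$.*

PROOF. We use induction on $|B|$. In each rough pond of a chain, take an optimal animal and extend it by (i) to the entrance and exit vertices. Adding the smooth ponds gives an animal of value at least

$$\sum\nolimits'\big(F(B_i)-2\varepsilon d(B_i)\big)-N. \tag{10}$$

Lemma 6(ii) now gives (ii). For (i), apply (ii) to the chain from $x$ to the given animal, and use $g\ge0$.

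For (iii), choose a minimal subpond meeting at least two of the animals. Each of its children meets exactly one. Extend these two animals within the respective children to the ends of the joining edge. This merges them and leaves them disjoint from the others. Repeat. □

PROOF OF THEOREM 1, ASSUMING PROPOSITION 7. Let $x\ne v_0$ be visited, and consider the chain from $x$ to $\{v_0\}$. Add $v_0$ to the animal in (10). By (6) and tameness,
$$\varepsilon\sum_id(B_i)-N-1\le Z_0-|x|/2.$$
By (9), $N\le1+\varepsilon\big(h(v_0)-h(x)+\sum_id(B_i)\big)$. With $R=1/(2\varepsilon)$, it follows that at all times

$$h(x)\le h(v_0)-R(|x|-2Z_0-4). \tag{11}$$

This proves (ii), with $Z=2Z_0+5$ for large $R$.

Some vertex has height tending to infinity. This follows from (11) if the range is infinite, and from the failure of (H0) if it is finite. By Lemma 5(iii), the local time of this vertex diverges. All its edges therefore open, and their ages diverge by Lemma 5(iv). Connectedness gives (i). On a finite graph, this argument needs no assumption on $W(0)$.

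For an edge $e=\{x,y\}$ with $y\ne v_0$, we have

$$L(y)\ge L(x)-\xi_e/W(0)-2K_0\zeta(y). \tag{12}$$

This is clear before $e$ opens, and follows from Lemma 5(iii) and (iv) afterwards. Summing along a geodesic ray and using the strong law, we see that the radius of the range is eventually at least a positive multiple of $h(v_0)$. By (11), it is at most $h(v_0)/R+O(1)$. Finally, for $R>\log D$, (1) and (11) give $n=\sum_eX_n^e=O(\max_eX_n^e)$. Hence $h(v_0)=W^*(n)+O(1)$ after $n$ steps, which proves (iii). □

2.4. *Proof of Proposition 7.* We first bound the volume of a pond, and then the lag with which it follows a rising neighbor.

LEMMA 9. *If $B$ is a rough pond whose proper subponds are tame, then*
$$|B|\le e^{K_1(1+\varepsilon d(B))}F(B).$$

PROOF. We use induction. By tameness and the choice of $M$, for small $\varepsilon$ every rough proper subpond $B'$ satisfies

$$\log(2D|B'|)\le F(B')/2\le g(B'). \tag{13}$$

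Put $r=1+\varepsilon d(B)$. Take a maximal family of disjoint animals in $B$, each of value at least $3r$ and size at most $e^{10r}$. By Lemma 8(iii), it has at most $F(B)$ members. Let $T$ be their union together with one vertex of $B$. Then $|T|\le2e^{10r}F(B)$.

Every subpond disjoint from $T$ has $F<8r$. Otherwise it would contain a minimal pond with $F\ge8r$. By (13) applied to the children, that pond would have at most $2e^{8r}$ vertices, and would supply another member of the family.

Every chain to $T$ has $\sum'g(B_i)<4r$. Otherwise, take its shortest initial segment with sum at least $4r$. The sum over this segment is at most $12r$. The segment has at most $4r+1$ rough ponds and, by Lemma 6(ii), at most $13r$ smooth ones. It thus has at most $e^{10r}$ vertices, and Lemma 8(ii) again contradicts maximality.

Consequently, a chain to $T$ has at most $5r$ smooth ponds, and (13) gives
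$$\prod_i2D|B_i|\le e^{4r}(2D)^{5r}.$$
At most $D|T|$ outlets lead into $T$, and at most $D|B'|$ lead into a pond $B'$. By induction on $k$, the sum of $|B_1|\prod_i(2D|B_i|)^{-1}$ over the chains to $T$ of length $k$ is at most $2^{-k}|T|$. Therefore $|B\setminus T|\le e^{4r}(2D)^{5r}|T|$, which proves the lemma. □

Together with (8), the lemma gives, under the same assumptions and for small $\varepsilon$,

$$\delta(B)\le K_3\log F(B)+d(B)/1000, \tag{14}$$

where $K_3$ depends on neither $\kappa$ nor $\varepsilon$.

Now fix $s\le t$, and take all ponds at time $s$. Write
$$\Delta(v)=[L(v)]_s^t,\qquad u(v)=\Delta(v)-K_0\zeta(v).$$
For an edge $e$ open at time $s$ and oriented from $z$ to $x$, put $J(e)=\Delta(z)+A_s(e)$. Lemma 5(iv) gives

$$A_t(e)\ge J(e)+u(x). \tag{15}$$

The *lag* $\Lambda(B)$ is the least nonnegative number such that, for all $v\in B$ and all open edges $e$ entering $B$,

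$$u(v)\ge J(e)-\ell(B)-\Lambda(B). \tag{16}$$

This definition has two immediate consequences.

(a) The outlet $e'$ of $B$, oriented outwards, satisfies $J(e')\ge J(e)-\Lambda(B)$.

(b) If $z$ is the outer end of the outlet, then $u\ge\Delta(z)-\Lambda(B)$ on $B$.

Rule (a) moves forwards along a chain, and rule (b) moves backwards. Put $\kappa_n=\kappa(2-n^{-1/4})$.

LEMMA 10. *A smooth pond has lag at most $\kappa$. If $B$ is rough, and it and its subponds are tame, then*
$$\Lambda(B)\le\kappa_{|B|}\big(F(B)-4\varepsilon d(B)\big).$$

PROOF. For $B=\{x\}$, Lemma 5(i) and (15) give $2\Delta(x)\ge J(e)+u(x)-\ell(B)-\delta(B)$. Thus $\Lambda(B)\le3K_0\zeta(x)$, which settles singletons for large $\kappa$, by (8).

We continue by induction on $n=|B|\ge2$, and omit the argument $B$ from $F,d,\ell,\delta$. Choose a subpond $T$ as follows.

* If $d\ge240\delta$ (the *deep* case), let $T$ be the largest subpond which contains a given highest vertex of $B$ and whose tree edges all have ages at least $\ell+3\delta$.
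* Otherwise (the *shallow* case), pass repeatedly to the larger child until a singleton $T$ is reached. Subponds disjoint from $T$ then have size at most $n/2$.

Put $\theta=\ell(T)-\ell$. Then $\theta\le3\delta$ in the deep case, and $\theta\le d$ in the shallow case.

*Step 1: a recursion.* Let $e$ enter $B$ at $x$, and let $v\in B$. Consider the chains from $x$ and from $v$ to $T$, either of which may be empty. Let $\Sigma$ be the sum of the lags of their ponds, each pond counted once. We claim that

$$J(e)-\ell-u(v)\le\Sigma+\theta+\delta+2K_0\zeta(T). \tag{17}$$

All levels in these chains are at most $\ell(T)$. If the chains meet, use (a) up to their first common pond, (16) in that pond, and (b) from there to $v$. This gives (17).

Otherwise, let $J'$ be $J(e)$ minus the sum of the lags in the chain from $x$. By (a), $u\ge J'-\ell(B_i)$ on each pond $B_i$ of this chain. Follow $e$, and then the tree edges and outlets of the chain, until $T$ is entered at a vertex $w$. By (15), at time $t$ the last edge of this path has age at least $J'+u(w)$, and all the others have ages at least $2J'-\ell(T)$. Put
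$$b=\min\{J'+u(w),\ 2J'-\ell(T)\}.$$

Let $b'$ be the minimum of $b$ and the time-$t$ ages of the tree edges of $T$. Every $y\in T$ has $b_t(y,B)\ge b'$ and $b_s(y,B)\le\ell$. So Lemma 5(i) gives

$$2\Delta(y)\ge b'-\ell-\delta,\qquad y\in T. \tag{18}$$

By Lemma 5(iv), each tree edge of $T$ then has time-$t$ age at least
$$(\ell+3\delta)+(b'-\ell-\delta)-\delta>b'.$$
Hence $b'=b$. If $b=J'+u(w)$, then (18) at $w$ gives $b\ge2J'-\ell-\delta-2K_0\zeta(T)$. Otherwise $b=2J'-\ell-\theta$. In both cases, (18) yields
$$u\ge J'-\ell-\theta-\delta-2K_0\zeta(T)\qquad\text{on }T.$$
Applying (b) along the chain from $v$ proves (17).

*Step 2: the ponds in the chains.* Their union splits into at most two disjoint chains inside $B$. Let $\kappa'=\kappa_n$ in the deep case and $\kappa'=\kappa_{n/2}$ in the shallow case. The induction hypothesis and Lemma 6(ii) give
$$\Sigma\le\kappa'\Big(\sum\nolimits'g(B_i)+2\varepsilon d\Big).$$
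Take the animals that Lemma 8(ii) provides in the two chains and, if $F(T)>0$, an optimal animal in $T$. Joining them by Lemma 8(iii) gives $F\ge\sum'g(B_i)+F(T)^+-6\varepsilon d$. Therefore

$$\Sigma\le\kappa'\big(F-F(T)^++8\varepsilon d\big). \tag{19}$$

*Step 3: the deep case.* Here $d(T)\ge d/2$, so $T$ is rough, and $d\le20\kappa F(T)$ by tameness. For large $\kappa$,
$$\theta+\delta\le\frac d{60}\le\frac{\kappa F(T)}3,\qquad2K_0\zeta(T)\le\frac{\kappa F(T)}3,\qquad12\varepsilon d\le\frac{F(T)}3.$$
Together with (17) and (19), these inequalities prove the lemma in this case.

*Step 4: the shallow case.* By (14), $\delta\le2K_3\log F$ and $d\le480K_3\log F$. For small $\varepsilon$, Lemma 9 then gives $n\le e^{K_1}F^2$. Also $2K_0\zeta(T)\le2K_0\zeta_0+\kappa F(T)^+$. By (17) and (19), it suffices to check that
$$(\kappa_n-\kappa_{n/2})F\ge24\kappa\varepsilon d+d+\delta+2K_0\zeta_0.$$
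The left side is at least $\kappa e^{-K_1}\sqrt F/6$. The right side is at most $(1000K_3+2K_0\zeta_0)\log F$. So the inequality holds for large $\kappa$. □

PROOF OF PROPOSITION 7. We use induction on the jump time $t$ and, for each $t$, on the size of the pond $S$. We may assume that $d(S)>0$, so that $S$ is rough. Write $\delta=\delta(S)$ and $F=F(S)$. Let $y$ be a highest vertex of $S$, and let $s$ be the time of its first visit. Then $s<t$ and $L_s(y)=0$.

Let $t'$ be the first time in $[s,t]$ at which $b(y,S)\ge\delta$, with $t'=t$ if there is none. Since $b_t(y,S)\le\ell(S)$, Lemma 5(ii) and (iii) give

$$d(S)\le2L_{t'}(y)+K_0\zeta(S). \tag{20}$$

If $t'=s$, we are done by (8). Assume $t'>s$, and take lags over $[s,t']$.

Consider, at time $s$, the chain from $y$ to $S^c$. Its ponds lie in $S$, and all ponds at time $s$ are tame. The only open edge at $y$ is the youngest of all. So the first pond is $B_1=\{y\}$, and its outlet has $J=L_{t'}(y)$.

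The tree edges and outlets of the chain contain a path from $y$ to $S^c$. Some edge of this path still has age less than $\delta$ just before $t'$. It is a tree edge or the outlet of some $B_k$, and thus $\ell(B_k)<\delta$. By (15), it has an end $v\in B_k$ with $u(v)\le\delta$. Rule (a) and (16) now give
$$L_{t'}(y)\le2\delta+K_0\zeta(y)+\sum_{i\le k}\Lambda(B_i).$$

Apply (9) to $B_1,\dots,B_k$. Together with Lemma 10 and with (10), respectively, it yields
$$\sum_{i\le k}\Lambda(B_i)\le2\kappa\Big(\sum\nolimits'g(B_i)+1+\varepsilon\delta\Big),\qquad F\ge\sum\nolimits'g(B_i)-1-\varepsilon\delta.$$
Substitute these bounds in (20). The proper subponds of $S$ at time $t$ are tame, so (14) applies to $S$. Using also (8), we obtain for large $\kappa$
$$d(S)\le5\delta+4\kappa(F+2)+3K_0K_2F\le8\kappa F+d(S)/200.$$
Hence $S$ is tame. □

**3. Proof of Theorem 3.** We return to discrete time. Fix distinct edges $e,e'$ and put
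$$Y_n=W^*(X_n^e)-W^*(X_n^{e'}).$$
For adjacent edges, this is the process studied in [11]. We turn it into an approximate martingale by adding an electrical potential, and exclude a zero limit by a variance argument in the spirit of [11, 14]. Say that $e$ *leads* at time $n$ if $X_n^e=\max_fX_n^f$.

PROPOSITION 11. *Almost surely, $Y_n$ has a finite limit, and this limit is nonzero if $e$ leads infinitely often.*

PROOF. Let $b_n$ be the largest $b$ such that $e$ and $e'$ belong to a connected set of edges, each traversed at least $b$ times. All edges are traversed infinitely often, so $b_n\to\infty$. We only consider times at which $b_n\ge1$. Almost surely,

$$\sup_n\sum_f\big(1\wedge X_n^f/b_n\big)^{1/4}<\infty. \tag{21}$$

This is trivial on a finite graph. Otherwise, (12) and Lemma 5 give $a(b_n)\ge h(v_0)-O(1)$, and (21) follows from (1) and (11) with $R>4\log D$.

Fix an integer $H$, and let $\tau$ be the first time at which the sum in (21) exceeds $H$. It suffices to prove the proposition on $\{\tau=\infty\}$. We start from a time $n<\tau$, so that the sum is at most $H+1$ up to and including time $\tau$. Constants $c,C>0$ may now depend on $H$, $D$ and $W$. By (H1) and (H2),
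$$W(j)/j\le CW(k)/k\quad(1\le j\le k),\qquad W(2k)\le CW(k).$$

*Step 1: convergence.* Give each open edge $f$ the conductance $w_m(f)=W(X_m^f)$. Let $v_m$ be the function on the visited vertices which vanishes at $v_0$ and solves
$$\sum_yw_m(\{x,y\})(v_m(x)-v_m(y))=\mathbb 1_{\{x\in e\}}-\mathbb 1_{\{x\in e'\}}.$$
No edge carries a current greater than 2. Also, $e$ and $e'$ are connected through at most $H+1$ edges with counts at least $b_m$. Hence the oscillation of $v_m$ is at most $C/W(b_m)$.

Let step $m$ traverse an edge $f$ with current count $k_m$, and put $\rho_m=k_m\vee b_m$. Define
$$D_m=\mathbb 1_{\{k_m\ge1\}}\big(Y_{m+1}-Y_m+v_m(I_{m+1})-v_m(I_m)\big).$$
The equation for $v_m$ says that $\mathbb E(D_m\mid\mathcal F_m)=0$. Moreover, $|D_m|+|\nabla_fv_m|\le C/W(\rho_m)$, where $\nabla_fv_m=0$ for a step to a new vertex.

The difference $v_{m+1}-v_m$ is the potential of a current of size $|w_{m+1}(f)-w_m(f)||\nabla_fv_m|$ sent across $f$. By (H2), the increment of $Y_m+v_m(I_m)$ is therefore $D_m+r_m$, where
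$$|r_m|\le\frac C{(k_m+1)W(\rho_m)}.$$

For an integer $B$, a step with $\rho_m<B$ increases $\sum_f(X^f\wedge B)$ by 1, and increases $\sum_f(X^f\wedge B)^{1/4}$ by at least $1/(4k_m+4)$. Before such a step, these sums are at most $CB$ and $CB^{1/4}$. So, counting steps up to $\tau$,

$$\#\{m:\rho_m<B\}\le CB,\qquad\sum_{m:\rho_m<B}\frac1{k_m+1}\le CB^{1/4}. \tag{22}$$

Write $b=b_n$ and $\gamma=b/W(b)^2$. Summing over dyadic ranges of $\rho_m\ge b$ gives

$$\sum_{m=n}^\tau D_m^2\le C\gamma,\qquad\sum_{m=n}^\tau|r_m|\le Cb^{-1/4}\sqrt\gamma. \tag{23}$$

Thus $\mathcal M=\sum_{m=n}^\tau D_m$ converges. On $\{\tau=\infty\}$, the limit $Y_\infty$ exists and

$$|Y_\infty-Y_n-\mathcal M|\le Cb^{-1/4}\sqrt\gamma. \tag{24}$$

*Step 2: a lower bound on the fluctuations.* Suppose that $e$ leads at time $n$, that $b$ is large, and that $P(\tau=\infty\mid\mathcal F_n)\ge1/2$. We claim that

$$\mathbb E\big((Y_n+\mathcal M)^2\mid\mathcal F_n\big)=Y_n^2+\mathbb E\Big(\sum_{m=n}^\tau D_m^2\Bigm|\mathcal F_n\Big)\ge c\gamma. \tag{25}$$

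Let $Q$ be a large constant. There are three cases.

First suppose that $X_n^{e'}\ge Qb$. Then $e$ and $e'$ are separated by edges with counts at most $b$. By the bound on the sum in (21), their total conductance is at most $CW(b)$. So the energy of $v_n$ is at least $c/W(b)$. On $\{\tau=\infty\}$, the energy of $v_m$ tends to 0. By the variational principle, step $m$ lowers it by at most
$$|w_{m+1}(f)-w_m(f)|(\nabla_fv_m)^2\le C\frac{W(\rho_m)}{\rho_m}(\nabla_fv_m)^2.$$
By (22), the steps with $\rho_m\ge Qb$ lower it by at most $C/(QW(b))$ in total. For large $Q$, the other steps must therefore satisfy $\sum(\nabla_fv_m)^2\ge c\gamma$. None of them traverses $e$ or $e'$, and only $O(b^{1/4})$ of them are first traversals. Hence $\sum D_m^2\ge c\gamma$ on $\{\tau=\infty\}$, which gives (25).

Next suppose that $X_n^e<2Qb$. During the next $b$ visits to the ends of $e$, all counts at those vertices are at most $Cb$. At each such visit, the following two steps traverse $e$ with probability at least $c$. In that event $D_m+D_{m+1}\ge c/W(b)$, because the potential terms cancel up to $C/(bW(b))$. This again gives (25).

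In the remaining case, $X_n^{e'}<Qb$ and $X_n^e\ge2Qb$. Then $Y_n\ge cb/W(b)$, and (25) is immediate.

*Step 3: the limit is not zero.* By Burkholder's inequality and (23), $\mathbb E(\mathcal M^4\mid\mathcal F_n)\le C\gamma^2$. Together with (25), the Paley–Zygmund inequality gives
$$P\big(|Y_n+\mathcal M|\ge c\sqrt\gamma\mid\mathcal F_n\big)\ge c.$$
By (24), the event $E=\{\tau=\infty,\ Y_\infty=0\}$ therefore satisfies $P(E\mid\mathcal F_n)\le1-c$ whenever $e$ leads and $b_n$ is large. (This is trivial if $P(\tau=\infty\mid\mathcal F_n)<1/2$.) Lévy's 0–1 law shows that, almost surely on $E$, the edge $e$ leads only finitely often. □

PROOF OF THEOREM 3. Only finitely many edges ever lead after the first step, by (11) or by finiteness of $\mathcal G$. Let $e_*$ be one that leads infinitely often. By Proposition 11, for every $f\ne e_*$,
$$W^*(X_n^{e_*})-W^*(X_n^f)\longrightarrow u_f\in(0,\infty).$$
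In particular, $e_*$ leads at all large times. As $j,k\to\infty$ with $j\le k$,
$$W^*(k)-W^*(j)=(\sigma^{-1}+o(1))\log(k/j).$$
Hence $X_n^f/X_n^{e_*}$ tends to $e^{-\sigma u_f}$, which is positive if $\sigma<\infty$ and zero if $\sigma=\infty$.

On an infinite graph, (1) and (11) bound these ratios by the summable family $e^{R(Z-|f|)}$. Since $n=\sum_fX_n^f$, dominated convergence gives both statements. □
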